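\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{theo}{Theorem}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\bX}{\mathbf X}
\newcommand{\bx}{\mathbf x}
\newcommand{\ba}{\mathbf a}
\newcommand{\br}{\mathbf r}
\newcommand{\e}{\varepsilon}
\newcommand{\cv}{\mathrm{cv}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\TV}{\mathrm{TV}}

\title{The Exact Price of Combining Estimators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We determine the best oracle inequality for combining $M$ estimators of a
regression function from $n$ observations, for a general loss, a general noise
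model and every leading constant. The minimax remainder is at most
$\omega(\log M/(n+1))$, where $\omega$ is the value of an optimization problem
involving a single observation, and this bound is asymptotically exact. It is
achieved by a nonlinear function of the $M$ predictions. A second formula gives
the exact remainder of convex aggregation, so that the benefit of nonlinearity
can be computed. For bounded responses and quadratic risk, convex aggregation
needs four times as many observations in the worst case. For every $L^p$ risk
with $p\ne2$, it cannot even reach the optimal leading constant. We identify
that constant and attain it with an explicit estimator. The same construction
combines densities in total variation with the optimal factor $2$ and a sample
size of optimal order.
\medskip

\noindent\emph{Index terms} --- Combining estimators, Minimax risk, Mutual
information, Nonlinearity, Oracle inequality.
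\medskip

\noindent\emph{2010 Mathematics Subject Classification}: 62G05, 62G08, 62C20.
\end{abstract}

\section{Introduction}

A statistician who holds $M$ estimators of the same function, or
\emph{machines}, seldom knows which one to trust. The usual remedy is to merge
them with the help of $n$ further observations, and the guarantee sought is an
oracle inequality
\begin{equation}\label{eq:oracle}
\text{risk of the combination}\ \le\ C\times\text{risk of the best machine}
\ +\ \text{remainder}.
\end{equation}
Most procedures, including exponential weights and the Super Learner (van der
Laan et al., 2007), return a convex combination of the machines. Biau et al.\
(2016) proposed instead to pass the vector of predictions through a nonlinear
rule, which they call a collective. For their estimator COBRA and the quadratic
risk, they proved \eqref{eq:oracle} with $C=1$ and a remainder of order
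$n^{-2/(M+2)}$, under boundedness and Lipschitz conditions. Their proposal
raises two questions. What is the best inequality \eqref{eq:oracle} that any
combination can satisfy? Does a nonlinear rule achieve anything that convex
weights cannot?
\medskip

The literature answers the first question one loss at a time. For the quadratic
risk, the optimal remainder is of order $\log M/n$ (Tsybakov, 2003), and convex
weights reach this order (Yang, 2000; Catoni, 2004; Juditsky et al., 2008;
H{\o}gsgaard et al., 2026). Audibert (2009) gives upper and lower bounds for
many prediction losses. For $L^p$ distances to the unknown function,
Goldenshluger (2009) obtains the leading constant $3$ in Gaussian white noise.
For densities in total variation, the factor $3$ of Yatracos (1985) and Devroye
and Lugosi (2001) was lowered to its optimal value $2$ by Bousquet et al.\
(2019), and Aamand et al.\ (2025) showed that mixtures of many candidates
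cannot achieve this improvement. The closest general result is the theorem of
Vovk (1998), which describes the attainable constants in sequential prediction.
It concerns adversarial sequences and losses that are observed. It thus gives no
lower bound for i.i.d.\ data, and it does not apply to a loss such as the $L^1$
distance to the regression function.
\medskip

This article answers both questions for general losses. The principle is that
the $n$ observations together carry at most $\log M$ units of information on the
identity of the best machine. The remainder is the largest damage that can be
done at a single point with a budget of $\log M/n$ units. This yields one
formula for arbitrary combinations and another for convex ones, each with a
matching lower bound.
\medskip

A toy example shows why the two differ. Fix a small $\delta>0$. At each point,
each of many machines independently predicts $0$ with probability $\delta$, and
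$\delta$ otherwise. One machine is special. Where it predicts $\delta$, the
regression function equals $\delta$. Where it predicts $0$, the regression
function equals $1$ on a finely scattered fraction $\delta$ of the points, and
$0$ on the rest. A binary response has mean $\delta$ in both cases, so the data
do not reveal the special machine. Its $L^1$ error is $\delta^2$. The average of
the machines has error close to $3\delta^2$, whereas their pointwise median has
error close to $2\delta^2$. We shall see that $3$ and $2$ are the optimal $L^1$
constants for convex and for nonlinear combinations.
\medskip

Our tools have known origins. The upper bound joins the progressive mixtures of
Catoni and Yang to a minimax argument of the type used by Lattimore and
Gy\"orgy (2021) in partial monitoring, a subject in which Rustichini (1999)
studied the cost of states that the signals cannot distinguish. The lower bound
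rests on the soft covering argument of Wyner (1975) and Han and Verd\'u (1993);
randomly drawn experts also underlie Vovk's lower bound. To our knowledge, the
exact formulas, the optimal $L^p$ constants, and the separations between convex
and nonlinear combination in regression are new.
\medskip

Section~\ref{sec:theory} defines the combined estimator and states the main
theorem. Section~\ref{sec:examples} evaluates the formulas for $L^p$ risks and
gives explicit procedures. All proofs are in the Supplementary Material.

\section{The combined estimator}\label{sec:theory}

\subsection{Notation}

Let $\Theta$ and $\cA$ be compact metric spaces, of states and of predictions.
Let $(Q_\theta)_{\theta\in\Theta}$ be probability measures on a measurable
space $\mathcal Y$, with $\theta\mapsto Q_\theta$ continuous in total
variation. We observe i.i.d.\ copies $(\bX_1,Y_1),\dots,(\bX_n,Y_n)$ of a pair
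$(\bX,Y)$. The law of $\bX$ on $\R^d$ is arbitrary and unknown. Given $\bX$,
the response $Y$ has law $Q_{r^\star(\bX)}$, for an unknown measurable
$r^\star:\R^d\to\Theta$. This covers classification with finitely many labels,
as well as Gaussian or Poisson regression with a bounded mean.
\medskip

The loss $L:\Theta\times\cA\to[0,\infty)$ is continuous, and we assume that
$L(\theta_0,a_0)=0$ for some pair $(\theta_0,a_0)$. The risk of an estimator
$T$, possibly randomized, is
\[
\cR(T)=\E L\big(r^\star(\bX),T(\bX)\big),
\]
the expectation being over the sample, $\bX$ and the randomization. The
machines $\br=(r_1,\dots,r_M)$, $M\ge2$, are measurable maps from $\R^d$ to
$\cA$. As in Biau et al.\ (2016), they are trained on a separate sample, and we
treat them as fixed. For $C\ge1$, the best remainder in \eqref{eq:oracle} is
\[
\Psi_C(n,M)=\sup_{\br}\ \inf_T\ \sup_{\text{law of }(\bX,Y)}
\Big\{\cR(T)-C\min_{m}\cR(r_m)\Big\}.
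\]
Whenever we speak of convex aggregation, $\cA$ is a convex subset of a
Euclidean space and $L(\theta,\cdot)$ is convex. We then define
$\Psi_C^{\cv}(n,M)$ in the same way, with $T$ restricted to the form
$\sum_m\hat w_mr_m$, where $\hat w$ is a probability vector computed from the
sample.
\medskip

Both quantities are governed by a problem with one observation. A \emph{local
model} consists of random variables $(S,A,\theta,Y)$ and measures $(\nu_s)$
such that:
\begin{itemize}
\item $S$ takes finitely many values, $A$ takes finitely many values in $\cA$,
and $\theta$ takes values in $\Theta$;
\item given $(S,A,\theta)$, the variable $Y$ has law $Q_\theta$;
\item $\nu_s$ is a finitely supported probability on $\cA$ that dominates the
law of $A$ given $S=s$.
\end{itemize}
One should think of $S$ as the visible type of a point, of $A$ as the
prediction of the best machine there, and of $\nu_S$ as the distribution of the
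other predictions. The \emph{cost} of the local model is
\[
K=\E\log\frac{\Pb(A\,|\,S,Y)}{\nu_S(A)}
=I(A;Y\,|\,S)+\E\,\KL(\Pb_{A|S}\,\|\,\nu_S),
\]
where $I$ is the mutual information and $\KL$ the Kullback--Leibler divergence.
Writing $\bar\nu_s$ for the mean of $\nu_s$, its two \emph{gains} are
\[
G=\E\min_{a\in\cA}\E[L(\theta,a)\,|\,S]-C\,\E L(\theta,A),\qquad
G^{\cv}=\E L(\theta,\bar\nu_S)-C\,\E L(\theta,A).
\]
For $R\ge0$, we take suprema over local models and set
\begin{equation}\label{eq:omega}
\omega_C(R)=\sup\{G:K\le R\},\qquad \omega_C^{\cv}(R)=\sup\{G^{\cv}:K\le R\}.
\end{equation}
These functions are bounded and nondecreasing. They are nonnegative, as the
constant model $(\theta,A)=(\theta_0,a_0)$ shows. They are also concave, since
two local models can be mixed by recording the choice in $S$.
\medskip

We now describe the collective. A \emph{rule} associates with each probability
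vector $w\in\R^M$ and each $\ba\in\cA^M$ a probability $\rho$ on $\cA$, used to
predict, and a map $q$ from $\mathcal Y$ to probability vectors, used to update
the weights. Start from the uniform vector $w_0$. For $i=1,\dots,n$, let
$w_i=q(Y_i)$, where $q$ is associated with $(w_{i-1},\br(\bX_i))$. To predict
at $\bx$, pick $i$ uniformly in $\{0,\dots,n\}$ and draw $T_n(\bx)$ from the
measure $\rho$ associated with $(w_i,\br(\bx))$. Like COBRA, $T_n$ sees the
query point only through $\br(\bx)$. For a convex loss, the random draw can be
replaced by its mean.

\subsection{Theoretical performance}

The first result says that any affine bound on the local problem turns into an
oracle inequality.

\begin{pro}\label{pro:upper}
Let $\lambda\ge0$ and $b$ satisfy $G\le b+\lambda K$ for all local models, and
let $\e>0$. There is a measurable rule such that, for all $\theta$ and $m$,
\begin{equation}\label{eq:rule}
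\int L(\theta,a)\,\rho(\mathrm da)-C\,L(\theta,a_m)
< b+\e+\lambda\int\log\frac{q_m(y)}{w_m}\,Q_\theta(\mathrm dy)
\end{equation}
for every $\ba$ and every $w$ that the procedure can reach. For all machines
and all distributions, the resulting collective satisfies
\[
\cR(T_n)\le C\min_m\cR(r_m)+b+\e+\frac{\lambda\log M}{n+1}.
\]
If $G^{\cv}\le b+\lambda K$ for all local models, a convex aggregate satisfies
the same inequality.
\end{pro}

When the state is observed and $b=0$, optimizing over $q$ in \eqref{eq:rule}
gives back the condition behind Vovk's aggregating algorithm. In general the
loss is never seen, and the update $q$ acts as a substitute for it. The next
result goes the other way: every local model yields a lower bound.

\begin{pro}\label{pro:lower}
Consider a local model in which all atoms of all the $\nu_s$ have mass at least
$e^{-B}$, with $B\ge1$. Let $\kappa\in(0,1]$ and $\e\in(0,1/3)$. If
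$B\le\e\log M$ and $n\kappa K\le(1-3\e)\log M$, then
\[
\Psi_C(n,M)\ge\kappa\Big[G-2\|L\|_\infty
\exp\Big(-\frac{\e^2\log M}{7B}\Big)\Big].
\]
The same holds with $\Psi_C^{\cv}$ and $G^{\cv}$.
\end{pro}

The two bounds meet, which is our main result.

\begin{theo}\label{theo:main}
Let $(\Psi,\omega)$ denote either $(\Psi_C,\omega_C)$ or
$(\Psi_C^{\cv},\omega_C^{\cv})$.
\begin{enumerate}
\item[(i)] For all $n$ and $M$,
\[
\Psi(n,M)\le\omega\Big(\frac{\log M}{n+1}\Big).
\]
\item[(ii)] If $n,M\to\infty$ and $\log M/n\to R\in[0,\infty)$, then
$\Psi(n,M)\to\omega(R)$.
\item[(iii)] If $M\to\infty$ and $\log M/n\to0$, then
\[
\frac{n}{\log M}\,\Psi(n,M)\to\sup_{R>0}\frac{\omega(R)}R\in[0,\infty].
\]
\item[(iv)] Assume that $\cA$ lies in a Euclidean space and that
$L(\theta,\cdot)$ is Lipschitz, uniformly in $\theta$. If $n\to\infty$ and
$\log M/(\log n)^2\to\infty$, then
\[
\Psi(n,M)=(1+o(1))\ \omega\Big(\frac{\log M}{n}\Big).
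\]
\end{enumerate}
\end{theo}

Thus the main features of an aggregation problem can be read from $\omega$. By
(ii), a leading constant $C$ allows a vanishing remainder if and only if
$\omega(0)=0$. By (iii), the fast rate $\log M/n$ holds if and only if
$\omega(R)/R$ is bounded, and the slope at the origin is then the exact
constant. By (iv), $\omega$ also gives all slower rates with their constants.
The theorem does not give the exact value of $\Psi$ for a fixed small $M$.
\medskip

Large values of $M$ are natural here. To compete with a class of combinations
$f(\br)$, which is the aim of COBRA, one takes as machines the elements of a
fine net of that class. The value $\log M$ is then a metric entropy, typically
a power of $n$.
\medskip

Finally, \eqref{eq:omega} locates the two weaknesses of convex weights. They
force the prediction to be the mean of $\nu_S$, which may not be the best
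action. They also cannot react to the query point, so that a design which
favors one machine, and is paid for by the term $\KL(\Pb_{A|S}\|\nu_S)$, harms
them. That term is of no use against a collective, since $G$ does not involve
$\nu$.

\section{Implementation and examples}\label{sec:examples}

The rule of Proposition~\ref{pro:upper} solves a convex program, for which we
make no complexity claim in general. We now turn to cases where the formulas
can be evaluated and the estimator written down.
\medskip

Let $Y$ and the machines take values in $[0,1]$, let
$r^\star(\bx)=\E[Y|\bX=\bx]$, and let $L(\theta,a)=|\theta-a|^p$ with
$1\le p<\infty$. Replacing each $Y_i$ by a Bernoulli variable with mean $Y_i$
does not change $r^\star$. Hence the minimax remainders over all such
distributions are those of the model $Q_\theta=\mathrm{Bernoulli}(\theta)$, to
which Theorem~\ref{theo:main} applies. We begin with the risk studied by Biau
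et al.\ (2016).

\begin{theo}\label{theo:quad}
Let $p=2$. For all $n$ and $M$,
\[
\Psi_1(n,M)\le\frac{\log M}{2(n+1)},\qquad
\Psi_1^{\cv}(n,M)\le\frac{2\log M}{n+1}.
\]
In both inequalities, the ratio of the two sides tends to $1$ when $M\to\infty$
and $\log M/n\to0$.
\end{theo}

The constants $1/2$ and $2$ are familiar from the regret bounds of two
sequential algorithms (Haussler et al., 1998; Kivinen and Warmuth, 1999). The
theorem shows that the gap persists for i.i.d.\ data and for \emph{every} way
of choosing convex weights. For the same worst-case guarantee, such a method
needs four times as many observations as the best collective.
\medskip

For $p\ne2$, more data do not close the gap. Define
\[
c_p=\sup\frac{\|\xi-\E\xi\|_p}{\|\xi\|_p},\qquad
b_p=\sup\Big\{\frac{\|\theta-\E A\|_p}{\|\theta-A\|_p}:
\E[\theta|A]\text{ is constant}\Big\},
\]
where all variables are real and bounded, $A$ is finitely valued, and the
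denominators are nonzero. The first constant is classical (Franchetti, 1990;
M\'ori, 2009). One has $c_1=2$. For $1<p<\infty$, the supremum is attained by a
variable with two values, and
\[
c_p=\max_{0<\alpha<1}\big(\alpha^{p-1}+(1-\alpha)^{p-1}\big)^{1/p}
\big(\alpha^{1/(p-1)}+(1-\alpha)^{1/(p-1)}\big)^{1-1/p},
\]
which exceeds $1$ unless $p=2$. For instance, $c_4\approx1.21$.

\begin{theo}\label{theo:Lp}
Let $M\to\infty$ and $\log M/n\to0$.
\begin{enumerate}
\item[(i)] $\Psi_C(n,M)\to0$ if and only if $C\ge c_p^p$, and
$\Psi^{\cv}_C(n,M)\to0$ if and only if $C\ge b_p^p$.
\item[(ii)] $b_1=3$, $b_2=c_2=1$, and $b_p>c_p$ for every $p\ne2$.
\item[(iii)] For every $C$ and $R\le1$, $\omega_C(R)\ge2^{-p}R^{\min(1,p/2)}$.
For $p=1$, $\omega_2(R)\le\sqrt{R/2}$, and the ratio of the two sides tends to
$1$ as $R\to0$.
\end{enumerate}
\end{theo}

In terms of norms, the optimal leading constant is therefore $c_p$, and convex
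aggregation misses it for every $p\neq2$. The target $\E[Y|\br(\bX)]$ of COBRA
does have this constant, as one sees by applying the definition of $c_p$
conditionally on $\br(\bX)$. Estimating that target is a problem in dimension
$M$. The following collective has the same constant with a remainder that is
logarithmic in $M$.
\medskip

Let $n\ge2$, $k=\lceil\log_2n\rceil$ and $H=\{2^{-1},\dots,2^{-k}\}$. Put
$\varphi(u)=|u|^{p-1}\operatorname{sign}(u)$, and $W_{0,m,\eta}=1$ for $m\le M$
and $\eta\in H$. For $i=1,\dots,n$, proceed as follows.
\begin{enumerate}
\item Set $v_{i,m}=\sum_{\eta\in H}\eta W_{i-1,m,\eta}$, and let $T^{(i)}(\bx)$
be the smallest minimizer of $t\mapsto\sum_mv_{i,m}|r_m(\bx)-t|^p$.
\item Set $s_{i,m}(\bx)=\varphi(r_m(\bx)-T^{(i)}(\bx))$. The first-order
condition reads
\begin{equation}\label{eq:balance}
\sum_mv_{i,m}s_{i,m}(\bx)=0.
\end{equation}
For $p=1$, the machines with $r_m(\bx)=T^{(i)}(\bx)$ receive the common value
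$s_{i,m}(\bx)\in[-1,1]$ that makes \eqref{eq:balance} hold.
\item Set $g_{i,m}=s_{i,m}(\bX_i)\big(Y_i-T^{(i)}(\bX_i)\big)$ and
$W_{i,m,\eta}=W_{i-1,m,\eta}(1+\eta g_{i,m})$.
\end{enumerate}
The output is $\bar T_n=n^{-1}\sum_{i=1}^nT^{(i)}$. For $p=1$ it is an average
of weighted medians. The update is that of Cesa-Bianchi et al.\ (2007), mixed
over learning rates as in Koolen and van Erven (2015). Choosing the prediction
so that the total weight cannot grow is the idea of defensive forecasting (Vovk
et al., 2005). Below, norms are taken with respect to the law of $\bX$.

\begin{theo}\label{theo:explicit}
There is a constant $B_p$, depending only on $p$, such that for all machines,
all distributions and all $\delta\in(0,1)$, with probability at least
$1-\delta$,
\[
\|\bar T_n-r^\star\|_p\le c_p\min_m\|r_m-r^\star\|_p
+B_p\Big(\frac{\log(Mk^2/\delta)}{n}\Big)^{1/\max(p,2)}.
\]
\end{theo}

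By Theorems~\ref{theo:main} and \ref{theo:Lp}, neither the constant $c_p$ nor
the exponent of the remainder can be improved. We do not know whether the
factor $k^2$, which contributes a term $\log\log n$, can be removed for all
$p$.
\medskip

The theorem extends to combinations of the machines. The class $\mathcal F$ of
functions from $[0,1]^M$ to $[0,1]$ with a given Lipschitz constant has a
uniform $\e$-net of log-cardinality $O(\e^{-M})$. Run on this net with
$\e=n^{-1/(M+\max(p,2))}$, the procedure satisfies, for fixed $M$ and with
probability at least $1-1/n$,
\[
\|\bar T_n-r^\star\|_p\le c_p\inf_{f\in\mathcal F}\|f(\br)-r^\star\|_p
+O\big(n^{-1/(M+\max(p,2))}\big).
\]
No regularity of $\E[Y|\br(\bX)]$ is assumed.
\medskip

Finally, replacing the weighted median by a weighted quantile produces a
combination of densities that is itself a density.

\begin{theo}\label{theo:density}
Let $f_1,\dots,f_M$ be densities with respect to a $\sigma$-finite measure, and
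let $\delta\in(0,1)$. From $n$ i.i.d.\ observations with an arbitrary density
$f$, one can construct a density $\hat f$ such that, with probability at least
$1-\delta$,
\[
\TV(\hat f,f)\le2\min_m\TV(f_m,f)+\sqrt{\frac{8\log(M/\delta)}{n}}.
\]
\end{theo}

The factor $2$ is optimal (see Bousquet et al., 2019). Bousquet et al.\ (2021)
reached it with a sample size that is optimal up to logarithmic factors.
Theorem~\ref{theo:density} removes those factors: an accuracy $\e$ requires
$O(\log(M/\delta)/\e^2)$ observations, as for the factor $3$ of Yatracos.

\section*{References}
{\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt\parsep=1pt}
\item Aamand, A., Aliakbarpour, M., Chen, J.Y., Silwal, S., 2025. How fast can
you find a good hypothesis? Preprint.
\item Audibert, J.-Y., 2009. Fast learning rates in statistical inference
through aggregation. Ann. Statist. 37.
\item Biau, G., Fischer, A., Guedj, B., Malley, J.D., 2016. COBRA: A combined
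regression strategy. J. Multivariate Anal. 146. arXiv:1303.2236.
\item Boucheron, S., Lugosi, G., Massart, P., 2013. Concentration Inequalities.
Oxford University Press.
\item Bousquet, O., Braverman, M., Kol, G., Efremenko, K., Moran, S., 2021.
Statistically near-optimal hypothesis selection. FOCS.
\item Bousquet, O., Kane, D., Moran, S., 2019. The optimal approximation factor
in density estimation. COLT.
\item Catoni, O., 2004. Statistical Learning Theory and Stochastic
Optimization. Springer.
\item Cesa-Bianchi, N., Mansour, Y., Stoltz, G., 2007. Improved second-order
bounds for prediction with expert advice. Mach. Learn. 66.
\item Devroye, L., Lugosi, G., 2001. Combinatorial Methods in Density
Estimation. Springer.
\item Fan, K., 1953. Minimax theorems. Proc. Natl. Acad. Sci. USA 39.
\item Franchetti, C., 1990. The norm of the minimal projection onto hyperplanes
in $L^p[0,1]$ and the radial constant. Boll. Unione Mat. Ital. B 4.
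\item Goldenshluger, A., 2009. A universal procedure for aggregating
estimators. Ann. Statist. 37.
\item Han, T.S., Verd\'u, S., 1993. Approximation theory of output statistics.
IEEE Trans. Inform. Theory 39.
\item Haussler, D., Kivinen, J., Warmuth, M.K., 1998. Sequential prediction of
individual sequences under general loss functions. IEEE Trans. Inform. Theory
44.
\item H{\o}gsgaard, M.M., Rebeschini, P., Wegel, T., 2026. Aggregation with
exponential weights is optimal in expectation. arXiv:2607.02247.
\item Juditsky, A., Rigollet, P., Tsybakov, A.B., 2008. Learning by mirror
averaging. Ann. Statist. 36.
\item Kivinen, J., Warmuth, M.K., 1999. Averaging expert predictions. EuroCOLT.
\item Koolen, W.M., van Erven, T., 2015. Second-order quantile methods for
experts and combinatorial games. COLT.
\item van der Laan, M.J., Polley, E.C., Hubbard, A.E., 2007. Super Learner.
Stat. Appl. Genet. Mol. Biol. 6.
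\item Lattimore, T., Gy\"orgy, A., 2021. Mirror descent and the information
ratio. COLT.
\item M\'ori, T.F., 2009. Sharp inequalities between centered moments. J.
Inequal. Pure Appl. Math. 10.
\item Rustichini, A., 1999. Minimizing regret: The general case. Games Econom.
Behav. 29.
\item Tsybakov, A.B., 2003. Optimal rates of aggregation. COLT.
\item Vovk, V., 1998. A game of prediction with expert advice. J. Comput.
System Sci. 56.
\item Vovk, V., Takemura, A., Shafer, G., 2005. Defensive forecasting. AISTATS.
\item Wyner, A.D., 1975. The common information of two dependent random
variables. IEEE Trans. Inform. Theory 21.
\item Yang, Y., 2000. Combining different procedures for adaptive regression.
J. Multivariate Anal. 74.
\item Yatracos, Y.G., 1985. Rates of convergence of minimum distance estimators
and Kolmogorov's entropy. Ann. Statist. 13.
\end{list}}

\clearpage
\appendix
\begin{center}\large\textbf{Supplementary Material}\end{center}

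\section{Proofs}

\subsection{Proof of Proposition~\ref{pro:upper}}

We use the minimax theorem of Fan (1953) in the following form. Let $F(z,\pi)$
be real valued, convex in $z$ on a convex set, and concave and continuous in
$\pi$ on a compact convex set. Then $\inf_z\max_\pi F=\max_\pi\inf_zF$.

\paragraph{Construction of the rule.}
Choose $\gamma\in(0,1)$ with $-\lambda\log(1-\gamma)<\e$. Let $\mathcal W$ be
the set of probability vectors whose coordinates are all at least $\gamma/M$.
Fix $w\in\mathcal W$ and $\ba\in\cA^M$. Let $z=(\rho,q)$, where $\rho$ is a
probability on $\cA$ and $q:\mathcal Y\to\mathcal W$ is measurable. For a
probability $\pi$ on $\Theta\times\{1,\dots,M\}$, let $(\theta,J)$ have law
$\pi$, let $Y$ have conditional law $Q_\theta$, and put
\[
F(z,\pi)=\E\Big[\int L(\theta,a)\rho(\mathrm da)-C\,L(\theta,a_J)
-\lambda\log\frac{q_J(Y)}{w_J}\Big].
\]
This function is convex in $z$ and affine in $\pi$. It is weakly continuous in
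$\pi$, because $\log q_m$ is bounded and $\theta\mapsto Q_\theta$ is continuous
in total variation.

Given $\pi$, consider the local model with $S$ constant, $A=a_J$ and
$\nu=\sum_mw_m\delta_{a_m}$. Take for $\rho$ the point mass at a minimizer of
$a\mapsto\E L(\theta,a)$, and take $q_m(y)=(1-\gamma)\Pb(J=m|Y=y)+\gamma/M$. By
the data processing inequality,
\[
\E\log\frac{q_J(Y)}{w_J}\ge\log(1-\gamma)+\E\,\KL(\Pb_{J|Y}\|w)
\ge\log(1-\gamma)+K.
\]
Thus
\[
\inf_zF(z,\pi)\le G-\lambda K-\lambda\log(1-\gamma)
\le b-\lambda\log(1-\gamma).
\]
By the minimax theorem, some $z$ satisfies $\max_\pi F(z,\pi)<b+\e$. Taking
point masses for $\pi$ gives \eqref{eq:rule}.

For fixed $z$, the set of $(w,\ba)$ at which \eqref{eq:rule} holds for all
$\theta$ and $m$ is open in the compact set $\mathcal W\times\cA^M$. Finitely
many such sets cover it. The rule may therefore be chosen constant on the cells
of a finite Borel partition, and is measurable.

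\paragraph{The risk bound.}
Add an independent pair $(\bX_{n+1},Y_{n+1})$ and define $w_{n+1}$ accordingly.
Let $\cR_i$ be the risk of the prediction based on $w_i$. Apply \eqref{eq:rule}
with $w=w_i$, $\ba=\br(\bX_{i+1})$ and $\theta=r^\star(\bX_{i+1})$, and take
expectations:
\[
\cR_i-C\,\cR(r_m)\le b+\e+\lambda\,\E\log\frac{w_{i+1,m}}{w_{i,m}},
\qquad i=0,\dots,n.
\]
The logarithms sum to $\log(Mw_{n+1,m})\le\log M$. Averaging over $i$ proves
the bound.

In the convex case, replace $\rho$ throughout by the point mass at
$\sum_mw_ma_m=\bar\nu$, so that $z=q$. The same argument applies with $G^{\cv}$
in place of $G$. By convexity of the loss, the aggregate with weights
$(n+1)^{-1}\sum_{i=0}^nw_i$ has risk at most the average of the $\cR_i$. \qed

\subsection{Proof of Proposition~\ref{pro:lower}}

\paragraph{The machines and the prior.}
Dilute the local model: keep it with probability $\kappa$, and otherwise let
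$S$ take a new value $*$, with $\theta=\theta_0$, $A=a_0$ and
$\nu_*=\delta_{a_0}$. Fix a large integer $N$. The covariate is
$\bX=(S,U,a_1,\dots,a_M)$, where $U\in\{1,\dots,N\}$ and each $a_m$ lies in the
support of $\nu_S$. It ranges over a finite set, which we identify with a
subset of $\R^d$. The machines are $r_m(\bX)=a_m$.

The distribution of $(\bX,Y)$ is drawn at random. Let $J$ be uniform on
$\{1,\dots,M\}$. Independently, let the variables $\vartheta(s,u,a)$ be
independent, each with the law of $\theta$ given $(S,A)=(s,a)$. Given $J$, the
design is as follows. The pair $(S,a_J)$ has the diluted law of $(S,A)$. Given
this pair, the other $a_m$ are i.i.d.\ with law $\nu_S$. The variable $U$ is
uniform and independent of the rest. Finally,
$r^\star(\bX)=\vartheta(S,U,a_J)$. The prior mean of $\cR(r_J)$ is
$\kappa\,\E L(\theta,A)$, where here and below $\E L$ refers to the undiluted
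model.

Let $\bX_{n+1}$ be the query point and $\theta_i=r^\star(\bX_i)$. The variables
$U_1,\dots,U_{n+1}$ are distinct except with probability at most $(n+1)^2/N$.
When they are distinct, the $\theta_i$ are different entries of the table. Up
to this error in total variation, we may thus work in the \emph{ideal model}.
In that model, given $J$, the vectors $(S_i,a_{i,J},\theta_i,Y_i)$ are i.i.d.\
with the diluted law, the other $a_{i,m}$ are drawn independently from
$\nu_{S_i}$, and the $U_i$ are independent of everything else.

Since $N$ is arbitrary and $L\ge0$, it is enough to prove the following.
Conditionally on $S_{n+1}\ne*$, every randomized estimator has, in the ideal
model, an expected loss at least
\begin{equation}\label{eq:goal}
\E\min_a\E[L(\theta,a)|S]-2\|L\|_\infty\beta,
\qquad\text{where }\beta=\exp\Big(-\frac{\e^2\log M}{7B}\Big).
\end{equation}
For convex aggregates, the first term is to be replaced by
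$\E L(\theta,\bar\nu_S)$. From now on we condition on $S_{n+1}\ne*$.

\paragraph{Comparison with useless machines.}
Let $Z=\big((S_i,Y_i)_{i\le n},S_{n+1},\theta_{n+1}\big)$, whose law does not
depend on $J$. Let $\Pb_j$ be the law of $Z$ and all the $a_{i,m}$ given $J=j$.
Let $\Pb_0$ be the law under which $Z$ is unchanged and, given $Z$, all the
$a_{i,m}$ are independent with laws $\nu_{S_i}$. Then
\[
\Lambda_j=\frac{\mathrm d\Pb_j}{\mathrm d\Pb_0}
=\prod_{i=1}^n\frac{\Pb(A=a_{i,j}|S_i,Y_i)}{\nu_{S_i}(a_{i,j})}\times
\frac{\Pb(A=a_{n+1,j}|S_{n+1},\theta_{n+1})}{\nu_{S_{n+1}}(a_{n+1,j})}.
\]
Each of the $n+1$ factors is at most $e^B$. Let $\iota_i$ be the logarithm of
the $i$-th factor. Under $\Pb_j$, the variables $\iota_1,\dots,\iota_n$ are
i.i.d.\ with mean $\kappa K$. For $u\le B$,
\[
u^2e^u=\int_0^u(t+2)te^t\,\mathrm dt\le(B+2)\int_0^ute^t\,\mathrm dt
=(B+2)(ue^u-e^u+1).
\]
Since $e^{\iota_i}$ has mean $1$ under $\Pb_0$, integration under $\Pb_0$ gives
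$\E_j\iota_i^2\le(B+2)\kappa K$. Hence $\sum_{i\le n}\E_j\iota_i^2\le3B\log M$.

Bernstein's inequality (Boucheron et al., 2013, Chapter~2) states that a sum of
independent variables bounded above by $B$, whose second moments sum to at most
$v$, exceeds its mean by $t$ with probability at most
$\exp(-t^2/(2v+2Bt/3))$. We take $t=\e\log M$. Using
$n\kappa K\le(1-3\e)\log M$ and $\iota_{n+1}\le B\le\e\log M$, we obtain
\[
\Pb_j\big(\Lambda_j>M^{1-\e}\big)\le\beta.
\]

Under $\Pb_0$ and given $Z$, the $\Lambda_j$ are i.i.d.\ with mean $1$. Split
each of them according to whether it exceeds $M^{1-\e}$. The average of the
small parts has conditional variance at most $M^{-\e}$. The average of the
large parts has expectation at most $\beta$. Therefore
\[
\E_0\Big|\frac1M\sum_{j=1}^M\Lambda_j-1\Big|\le M^{-\e/2}+2\beta\le3\beta.
\]
The ideal model is thus within $2\beta$ of $\Pb_0$ in total variation.

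Under $\Pb_0$, given $S_{n+1}$, the state $\theta_{n+1}$ is independent of all
that the estimator sees. The expected loss is then at least
$\E\min_a\E[L(\theta,a)|S]$, which proves \eqref{eq:goal}. For a convex
aggregate, condition under $\Pb_0$ on $\hat w$, $S_{n+1}$ and $\theta_{n+1}$.
The prediction $\sum_m\hat w_ma_{n+1,m}$ has conditional mean
$\bar\nu_{S_{n+1}}$, and Jensen's inequality gives the lower bound
$\E L(\theta,\bar\nu_S)$. \qed

\subsection{Proof of Theorem~\ref{theo:main}}

We write $G$ for the relevant gain, and start with a technical lemma.

\begin{lem}\label{lem:cont}
The function $\omega$ is continuous on $[0,\infty)$.
\end{lem}

\begin{proof}
By concavity, only the origin needs attention. Let $b(\lambda)\ge0$ be the
supremum of $G-\lambda K$ over local models with constant $S$. Both $G$ and $K$
are averages over $S$, so $\omega(R)\le b(\lambda)+\lambda R$. It follows that
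$\omega(0+)\le b(\lambda)$ for all $\lambda$. Choose models with constant $S$
such that $G_j-jK_j\ge b(j)-1/j$. Then $K_j\to0$ and
$\liminf G_j\ge\omega(0+)$.

Along a subsequence, $(\theta_j,A_j)$ converges in law to some $(\theta,A)$,
and the reference measures $\nu^{(j)}$ converge weakly to some $\nu$. Since
$K_j=\KL(\Pb_{A_j,Y_j}\|\nu^{(j)}\otimes\Pb_{Y_j})$, Pinsker's inequality gives,
for $h$ continuous and $E$ measurable,
\[
\E[h(A_j)Q_{\theta_j}(E)]-\nu^{(j)}(h)\,\E Q_{\theta_j}(E)\to0.
\]
The map $\theta\mapsto Q_\theta(E)$ is continuous, so we may pass to the limit.
Hence $A$ has law $\nu$ and is independent of a response $Y$ drawn from
$Q_\theta$. By uniform continuity of $L$, the gains converge to the gain of the
limit. Rounding $A$ to a fine finite net, and taking its law as reference
measure, gives a local model with zero cost and an arbitrarily close gain. Thus
$\omega(0)\ge\omega(0+)$.
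\end{proof}

\paragraph{Proof of (i).}
Let $\lambda\ge0$ be a supergradient of $\omega$ at $R=\log M/(n+1)>0$. Every
local model satisfies $G\le\omega(K)\le\omega(R)-\lambda R+\lambda K$. Apply
Proposition~\ref{pro:upper} with $b=\omega(R)-\lambda R$, and let $\e\to0$.

\paragraph{Proof of (ii).}
The upper bound follows from (i) and Lemma~\ref{lem:cont}. Fix a local model
with $K<R$, or with $K=0$ if $R=0$. For $\kappa=1$ and $\e$ small, the
conditions of Proposition~\ref{pro:lower} eventually hold, so
$\liminf\Psi\ge G$. The supremum of these gains is $\omega(R)$, by continuity
of $\omega$.

\paragraph{Proof of (iii).}
The upper bound follows from (i). Fix $R>0$, $\e\in(0,1/3)$ and a local model
with $K\le R$. Let $\kappa=(1-3\e)\log M/(nR)$, which is eventually at most
$1$. Proposition~\ref{pro:lower} gives
$\liminf n\Psi/\log M\ge(1-3\e)G/R$. Optimize over $\e$, the model and $R$.

\paragraph{Proof of (iv).}
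The upper bound follows again from (i). If $\omega$ vanishes identically, so
does $\Psi$. Otherwise concavity gives $\omega(R)\ge c\min(R,1)$ for some
$c>0$. Let $R_n=\log M/n$ and $\e\in(0,1/4)$. Choose a local model with
$K\le(1-4\e)R_n$ and
\[
G\ge\omega((1-4\e)R_n)-n^{-2}\ge(1-4\e)\,\omega(R_n)-n^{-2}.
\]
Round $A$ and the $\nu_s$ to an $n^{-2}$-net of $\cA$ with $n^{O(1)}$ points.
By data processing, the cost does not increase. Next, mix each $\nu_s$ with the
uniform law on the net, giving the latter a weight $n^{-2}$. This adds at most
$2n^{-2}$ to the cost. By the Lipschitz assumption, the two steps change the
gain by $O(n^{-2})$.

Proposition~\ref{pro:lower} now applies for large $n$, with $\kappa=1$ and
$B=O(\log n)$. Its error term is $O(n^{-2})$, because
$\log M/(\log n)^2\to\infty$. Hence $\Psi\ge(1-4\e)\omega(R_n)-O(n^{-2})$.
Since $n^{-2}=o(\omega(R_n))$ and $\e$ is arbitrary, the result follows. \qed

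\subsection{Proof of Theorem~\ref{theo:quad}}

By Theorem~\ref{theo:main}, it suffices to show that the suprema of $G/K$ and
$G^{\cv}/K$ are $1/2$ and $2$, the gains being nonpositive when $K=0$.

Let $\mu=\E[\theta|S,A]$ and $\bar\mu=\E[\theta|S]$. Given $(S,A)$, the response
is Bernoulli with mean $\mu$. Pinsker's inequality therefore gives
\begin{equation}\label{eq:pinsker}
\E(\mu-\bar\mu)^2\le I(A;Y|S)/2\le K/2.
\end{equation}
Thus $G\le\E(\theta-\bar\mu)^2-\E(\theta-\mu)^2=\E(\mu-\bar\mu)^2\le K/2$.
Conversely, consider the model
\begin{equation}\label{eq:twopoint}
S\text{ constant},\qquad\theta=A\text{ uniform on }\{1/2-\delta,1/2+\delta\},
\qquad\nu=\text{law of }A.
\end{equation}
It has $G=\delta^2$ and $K=2\delta^2+O(\delta^4)$.

For convex aggregation, $\E[Y|S,A,\theta]=\theta$ implies
$G^{\cv}=\E[(Y-\bar\nu_S)^2-(Y-A)^2]$. We use the inequality
$\int h\,\mathrm dP\le\KL(P\|\nu)+\log\int e^h\mathrm d\nu$, conditionally on
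$(S,Y)$, to obtain
\[
\frac{G^{\cv}}2\le K+\E\log\int
e^{[(Y-\bar\nu_S)^2-(Y-a)^2]/2}\,\nu_S(\mathrm da)\le K.
\]
The last step holds because $a\mapsto e^{-(y-a)^2/2}$ is concave on $[0,1]$ for
$y\in\{0,1\}$. Conversely, let $S$ be constant, $\theta=1$, $\nu$ uniform on
$\{0,2\delta\}$, and $\Pb(A=2\delta)=1-\Pb(A=0)=(1+\delta)/2$. Then
$K=\delta^2/2+O(\delta^4)$ and
\[
G^{\cv}=(1-\delta)^2-(1-2\delta+2\delta^3)=\delta^2-2\delta^3.
\]
Letting $\delta\to0$ in both examples completes the proof. \qed

\subsection{Proof of Theorem~\ref{theo:Lp}}

The next lemma is a pointwise form of the definition of $c_p$.

\begin{lem}\label{lem:point}
There is a constant $\kappa_p\ge1$ such that, for all real $\theta$, $r$, $t$,
\[
|\theta-t|^p\le c_p^p|\theta-r|^p+\kappa_p\,\varphi(r-t)(\theta-t).
\]
For $p=1$, one may take $\kappa_1=1$ and give $\varphi(0)$ any value in
$[-1,1]$.
\end{lem}

\begin{proof}
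Let $p=1$. If $r>t$, then
$|\theta-t|-(\theta-t)=2(t-\theta)_+\le2|\theta-r|$. The case $r<t$ is
symmetric, and the case $r=t$ is immediate.

Let $p>1$ and $h(u)=|u-1|^p-c_p^p|u|^p$. By definition of $c_p$,
$\E h(\xi)\le0$ whenever $\E\xi=1$. For a variable $\xi$ supported on two
points $u<1<v$, this reads $h(v)/(v-1)\le h(u)/(u-1)$. Hence there is a number
$\kappa_p$ such that $h(u)\le-\kappa_p(u-1)$ for all $u$. Taking $u=0$ shows
that $\kappa_p\ge1$. For $t\ne r$, substitute $u=(\theta-r)/(t-r)$ and multiply
by $|t-r|^p$. For $t=r$, use $c_p\ge1$.
\end{proof}

\paragraph{Proof of (i).}
By Theorem~\ref{theo:main}(ii), we must decide when $\omega(0)=0$, and we may
take $S$ constant. Zero cost means that $\nu$ is the law of $A$ and that
$\E[\theta|A]$ is constant. Any bounded pair $(\theta,A)$ can be brought into
$[0,1]^2$ by a common affine map, which multiplies all losses by the same
factor. The convex statement is then the definition of $b_p$.

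For the other statement, put $\xi=\theta-A$. Then
$\theta-\E\theta=\xi-\E[\xi|A]$. The definition of $c_p$, applied conditionally
on $A$, gives $\min_a\E|\theta-a|^p\le c_p^p\,\E|\theta-A|^p$. Conversely, let
$\xi$ be any bounded variable and $\sigma$ an independent uniform sign. Put
$\theta=\sigma(\xi-\E\xi)$ and $A=-\sigma\E\xi$. Then $\E[\theta|A]=0$ and
$\|\theta-A\|_p=\|\xi\|_p$. Since $\theta$ is symmetric,
$\min_a\|\theta-a\|_p=\|\xi-\E\xi\|_p$. Therefore $\omega_C(0)>0$ for every
$C<c_p^p$.

\paragraph{Proof of (ii).}
Suppose that $\E[\theta|A]$ is constant. Then
\[
\theta-\E A=(\theta-A)-\E[\theta-A|A]+\E[\theta-A],
\]
so $b_p\le3$. For $p=2$, the variables $\theta$ and $A$ are uncorrelated, hence
$\E(\theta-A)^2=\E(\theta-\E A)^2+\operatorname{Var}A$ and $b_2=1$.

For $p=1$, we use the toy example. With probability $1-\delta$, let
$A=\theta=\delta$. Otherwise, let $A=0$ and let $\theta$ be Bernoulli with mean
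$\delta$. Then $\E[\theta|A]=\delta$, $\E|\theta-A|=\delta^2$ and
$\E|\theta-\E A|=\delta^2(3-4\delta+2\delta^2)$. Thus $b_1=3$.

Now let $p>1$ with $p\ne2$. Let $\xi$ attain $c_p$, and put $\zeta=\xi-\E\xi$.
Since $c_p>1$, we have $\E\xi\ne0$. Adding a constant to $\xi$ leaves $\zeta$
unchanged, so the strictly convex function $t\mapsto\E|\xi-t|^p$ is minimal at
$t=0$. Consequently, $\E\varphi(\xi)=0$ and $\E\varphi(\zeta)\ne0$.

Let $\sigma$ be independent of $\xi$, equal to $2$ with probability $1/3$ and
to $-1$ otherwise. Then $\E\sigma=0$, whereas
$\E\varphi(\sigma)=(2^{p-1}-2)/3\ne0$. Put $\theta=\sigma\zeta$ and
$A=t-\sigma\E\xi$. We have $\E[\theta|A]=0$ and $\E A=t$. As $t\to0$,
\begin{align*}
\E|\theta-A|^p&=\E|\sigma\xi-t|^p=\E|\sigma\xi|^p+o(t),\\
\E|\theta-\E A|^p&=\E|\sigma\zeta-t|^p
=c_p^p\,\E|\sigma\xi|^p-pt\,\E\varphi(\sigma)\,\E\varphi(\zeta)+o(t).
\end{align*}
For a small $t$ of the appropriate sign, the ratio of the second quantity to
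the first exceeds $c_p^p$. Hence $b_p>c_p$.

\paragraph{Proof of (iii).}
For every $C$, the model \eqref{eq:twopoint} has $G=\delta^p$ and
$K\le4\delta^2$. Thus $\omega_C(R)\ge2^{-p}R^{p/2}$ for $R\le1$. The case $R=1$
and concavity give $\omega_C(R)\ge2^{-p}R$. For $p=1$, the expansion
$K=2\delta^2+O(\delta^4)$ gives $\omega_2(R)\ge(1-o(1))\sqrt{R/2}$.

For the upper bound, let $t_S$ be a median of $A$ given $S$. Put
$s=\operatorname{sign}(A-t_S)$, with ties given a value in $[-1,1]$ such that
$\E[s|S]=0$. By Lemma~\ref{lem:point} and \eqref{eq:pinsker},
\[
G\le\E[s(\theta-t_S)]=\E[s(\mu-\bar\mu)]\le\sqrt{K/2}.
\]
This proves (iii). \qed

\subsection{Proof of Theorem~\ref{theo:explicit}}

Write $\E_{i-1}$ for the expectation given the first $i-1$ observations.

\begin{lem}\label{lem:prod}
Let $H\subset(0,1/2]$ be finite. Let the variables $g_{i,m}\in[-1,1]$ depend on
the first $i$ observations, and put
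$W_{i,m,\eta}=\prod_{j\le i}(1+\eta g_{j,m})$. Assume that
$\sum_{m,\eta}\eta W_{i-1,m,\eta}\,g_{i,m}=0$ for every $i$. For each fixed
$m$, with probability at least $1-\delta$, all $\eta\in H$ satisfy
\[
\sum_{i=1}^n\E_{i-1}g_{i,m}\le\frac{\log(M|H|^2/\delta)}{\eta}
+2\eta\sum_{i=1}^n\E_{i-1}g_{i,m}^2.
\]
\end{lem}

\begin{proof}
By assumption, $\sum_{m,\eta}W_{i,m,\eta}$ does not depend on $i$. Hence
$W_{n,m,\eta}\le M|H|$. For $u\ge-1/2$, one has $(1+u)^{-1}\le1-u+2u^2$, so
that
\[
\E_{i-1}(1+\eta g_{i,m})^{-1}
\le\exp\big(-\eta\E_{i-1}g_{i,m}+2\eta^2\E_{i-1}g_{i,m}^2\big).
\]
It follows that
$W_{n,m,\eta}^{-1}\exp\sum_i(\eta\E_{i-1}g_{i,m}-2\eta^2\E_{i-1}g_{i,m}^2)$ has
mean at most $1$. Apply Markov's inequality and a union bound over $\eta$.
\end{proof}

Let $m$ minimize $\|r_m-r^\star\|_p$, and call the minimum $o$. Define
\[
\Delta^p=\frac1n\sum_i\|T^{(i)}-r^\star\|_p^p,\qquad
D^p=\frac1n\sum_i\|T^{(i)}-r_m\|_p^p,\qquad
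V=\frac1n\sum_i\|s_{i,m}\|_2^2\le1.
\]
By convexity, $\|\bar T_n-r^\star\|_p\le\Delta$. By Minkowski's inequality,
$D\le\Delta+o$. Put $z=\log(Mk^2/\delta)/n$ and $\e=z^{1/\max(p,2)}$. We may
assume that $z\le1$, since the theorem is trivial otherwise.

By \eqref{eq:balance}, Lemma~\ref{lem:prod} applies. Moreover,
$\E_{i-1}g_{i,m}$ is the integral of $s_{i,m}(r^\star-T^{(i)})$, and
$\E_{i-1}g_{i,m}^2\le\|s_{i,m}\|_2^2$. Integrating Lemma~\ref{lem:point}, we
obtain, with probability at least $1-\delta$,
\[
\Delta^p\le(c_po)^p+\kappa_p\min_{\eta\in H}\Big(\frac z\eta+2\eta V\Big)
\le(c_po)^p+4\kappa_p\big(z+\sqrt{zV}\big).
\]
For the last step, let $\eta^*=\min(1/2,\sqrt{z/V})$, which is at least $1/n$,
and choose $\eta\in H$ in the interval $(\eta^*/2,\eta^*]$.

If $\Delta\le\max(c_po,\e)$, there is nothing left to prove. Otherwise
$D\le2\Delta$ and $(c_po)^p\le c_po\,\Delta^{p-1}$. Furthermore,
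$z\le\e^p\le\e\Delta^{p-1}$. If $p\le2$, Jensen's inequality gives
$V\le D^{2p-2}$, so $\sqrt{zV}\le\e(2\Delta)^{p-1}$. If $p\ge2$, then
$V\le D^p$, so $\sqrt{zV}\le(2\e\Delta)^{p/2}\le\e(2\Delta)^{p-1}$. Dividing by
$\Delta^{p-1}$ yields $\Delta\le c_po+2^{p+2}\kappa_p\,\e$. \qed

\subsection{Proof of Theorem~\ref{theo:density}}

Let $w$ be a probability vector with positive coordinates. Call $t$ a
$\tau$-quantile at the point $z$ if
\[
\sum_{m:\,f_m(z)<t}w_m\le\tau\le\sum_{m:\,f_m(z)\le t}w_m.
\]
We first show that, for some $\tau$, there is a density that is a
$\tau$-quantile at every point. Let $0=\tau_0<\dots<\tau_N=1$ be the subset
sums of $w$. For $\tau\in(\tau_{j-1},\tau_j)$, the $\tau$-quantile is unique
and does not depend on $\tau$; call it $u_j(z)$. Since $u_1=\min_mf_m$ and
$u_N=\max_mf_m$, there is an index $j$ with $\int u_j\le1\le\int u_{j+1}$. Both
$u_j$ and $u_{j+1}$ are $\tau_j$-quantiles, and so are their convex
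combinations. One of these combinations integrates to $1$.

Denote this density by $u$, and put $s_m=\operatorname{sign}(f_m-u)$. By the
quantile property, ties can be given a common value in $[-1,1]$ such that
$\sum_mw_ms_m(z)=1-2\tau_j$ for all $z$.

Let $Z_1,\dots,Z_n$ be the observations and $\eta=\sqrt{\log(M/\delta)/(2n)}$.
We may assume that $\eta\le1/2$, since the bound is trivial otherwise. Start
from $W_{0,m}=1$. At step $i$, let $u^{(i)}$ and $s_{i,m}$ be built as above
from weights proportional to $W_{i-1,m}$, and set
\[
g_{i,m}=\frac12\Big(s_{i,m}(Z_i)-\int s_{i,m}u^{(i)}\Big),\qquad
W_{i,m}=W_{i-1,m}(1+\eta g_{i,m}).
\]
The function $\sum_mW_{i-1,m}s_{i,m}$ is constant and $u^{(i)}$ is a density.
Hence $\sum_mW_{i-1,m}g_{i,m}=0$. Lemma~\ref{lem:point} with $p=1$ gives, after
integration,
\[
\TV(u^{(i)},f)\le2\,\TV(f_m,f)+\frac12\int s_{i,m}(f-u^{(i)})
=2\,\TV(f_m,f)+\E_{i-1}g_{i,m}.
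\]
Let $\hat f=n^{-1}\sum_iu^{(i)}$, and let $m$ minimize $\TV(f_m,f)$. By
convexity and Lemma~\ref{lem:prod} with $H=\{\eta\}$, with probability at least
$1-\delta$,
\[
\TV(\hat f,f)\le2\,\TV(f_m,f)+\frac{\log(M/\delta)}{n\eta}+2\eta
=2\,\TV(f_m,f)+\sqrt{\frac{8\log(M/\delta)}n}.
\]
This completes the proof. \qed

\end{document}
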